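\documentclass[10pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\usepackage[left=3.5cm,right=3.5cm,top=3cm,bottom=2.5cm]{geometry}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{rem}{Remark}

\renewcommand{\P}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\bN}{\mathbf{N}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\dd}{\mathrm{d}}
\DeclareMathOperator{\ecc}{ecc}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\dist}{dist}

\title{Intrinsic area near the origin and distances\\ in Brownian surfaces of large genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
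\maketitle
\vspace{-1.1cm}

\begin{abstract}
We study the area $A(t)$ of the ball of radius $t$ centred at a typical point of the Brownian surface of genus $g$, as $g\to\infty$.
When the total area is $80g$, we prove that $A$ follows a logistic curve, with a small relative error at all large radii, and that the midpoint of this curve lies at $\log(120g)$ plus a Gumbel variable.
We obtain the limit laws of the distance between two typical points and of the distance from a typical point to the farthest one.
We then show that the diameter is equivalent to $3\log g$.
These three distances are thus in the ratios $1:2:3$, and the two limit laws are those of first-passage percolation on the complete graph with $120g$ vertices.
The proofs rest on a comparison, up to a polynomial factor, between the labelled cubic map that encodes the surface and a walk with independent steps.
\end{abstract}

\section{Introduction}

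The Brownian surface of genus $g$ is the random compact metric space that describes large uniform quadrangulations of genus $g$.
For $g\geq 1$ it was obtained along subsequences by Bettinelli \cite{Bet10}, and its uniqueness was proved by Bettinelli and Miermont \cite{BM}, following the work of Le Gall \cite{L13} and Miermont \cite{M13} on the sphere.
It carries an intrinsic area measure.
A basic way of probing its geometry is to pick an origin according to this measure and to follow the area $A(t)$ of the ball of radius $t$ around it.

In genus $0$, much is known about $A$.
Using growth-fragmentations, Ged \cite{Ged} showed that in the Brownian plane $t^{-4}A(t)$ is stationary in $\log t$ and stays between two powers of $|\log t|$.
Le Gall then identified the area as a Hausdorff measure \cite{L22} and described the derivative of $A$ \cite{L25}.
In positive genus, Chapuy \cite{C10} expressed the law of $A$ in terms of the integrated super-Brownian excursion, and Guitter \cite{Gui} computed distance statistics on the torus.
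To our knowledge, these descriptions have not yielded the behaviour of $A$, of the typical distance or of the diameter when the genus grows.
This is the question that we answer here.

We give the surface area $80g$, which turns out to make the growth rate of balls equal to $1$.
Our first result, Theorem \ref{thm area}, says that for all large radii
\[
A(t)\approx \frac{80g\,We^{t}}{120g+We^t},
\]
where $W$ is asymptotically a standard exponential variable.
In contrast with the Brownian plane, the renormalised area $e^{-t}A(t)$ therefore settles down to a random constant, until the ball covers a positive fraction of the surface.

Our second result, Theorem \ref{thm distances}, concerns distances.
The distance between two typical points is $\log(120g)$ plus a fluctuation of order one.
The distance from a typical point to the farthest one is $2\log(120g)$ plus a fluctuation of order one.
Both limit laws are explicit.
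The diameter is $(3+o(1))\log g$.
The three constants and the two laws are exactly those found by Janson \cite{J99} for the complete graph with exponential edge lengths.

One motivation comes from random maps of high genus.
When the genus of a uniform triangulation is proportional to its size, Budzinski and Louf \cite{BL} identified the local limit, and Lions \cite{Lions} has since studied the case with boundaries.
Budzinski, Chapuy and Louf \cite{BCL} proved that the typical distance and the diameter are of logarithmic order.
They conjectured that both are equivalent to constant multiples of the logarithm of the size, the second constant being three times the first.
Theorem \ref{thm distances} establishes the counterpart of this conjecture for Brownian surfaces, and goes down to the fluctuations for typical points.
It corresponds to letting the size tend to infinity before the genus.
We do not treat the regime where they are proportional.

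The method is the following.
The surface is encoded by a cubic map with one face and real labels on its vertices.
As in the work of Chapuy, Marcus and Schaeffer \cite{CMS}, we order the vertices by label and record the number of edges crossing each level.
The main new step, Lemma \ref{lem domination}, is that the law of the resulting path is bounded by a polynomial in $g$ times the law of an explicit walk with independent steps.
To prove it, we forget that there is only one face and use a tangent line inequality.
The bound obtained in this way matches, up to a polynomial factor, the lower bound on the partition function given by the Painlev\'e I recurrence for the number of maps.
Our choice of walk was guided by the function $\cosh^{-2}(x/2)$, which is the classical instanton governing perturbation theory at large order for the cubic oscillator (see \cite{BLZ} for this method).

The paper is organised as follows.
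Section 2 recalls the encoding of Brownian surfaces, and Section 3 contains the statements.
In Section 4 we prove the comparison with the walk and deduce Theorem \ref{thm area}.
Section 5 deals with the diameter and the radius, with one subsection for each bound.
Section 6 translates the results for random quadrangulations.

\section{Brownian surfaces}

The letters $c$ and $C$ denote positive constants that do not depend on $g$ and may change from line to line.

\paragraph{The surface.}
Fix $g\geq1$ and take a uniform rooted bipartite quadrangulation of genus $g$ with $n$ faces.
Multiply its graph distance by $(9/(8n))^{1/4}$ and give mass $1/n$ to each vertex.
By Theorem 1.1 of \cite{BM}, this space converges in distribution as $n\to\infty$, for the Gromov--Hausdorff--Prokhorov topology.
The limit is the Brownian surface of genus $g$ and unit area.
The surface of area $a$ is obtained by multiplying distances by $a^{1/4}$ and the measure by $a$.
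We write $d$ for the distance, $\Vol$ for the area measure, and $o$ for an origin sampled from the normalised area measure.

\paragraph{The labelled encoding.}
We recall the description of the pointed surface from \cite{CMS,Bet10,BM}.
Set $m:=4g-2$.
A \emph{scheme} is a map of genus $g$ with one face, all of whose vertices have degree $3$.
It has $m$ vertices and $3m/2$ edges, and its face has $3m$ sides.
The vertices receive real labels, defined up to a common translation, and we write $x_e^-\leq x_e^+$ for the labels of the ends of an edge $e$.
Each edge $e$ has a length $L_e$, which is also the length $L_i$ of each of its two sides $i$, and each side has an area $a_i$.
Let $p_L$ be the centred Gaussian density of variance $L$, and $q_L(a):=(L/a)p_a(L)$.
Consider the measure
\begin{align}\label{eq measure}
\sum_{\text{schemes }\mathfrak s}\frac{1}{|\Aut\mathfrak s|}\,\dd x\,\prod_e p_{L_e}(x_e^+-x_e^-)\,\dd L_e\prod_i q_{L_i}(a_i)\,\dd a_i,
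\end{align}
where $\dd x$ is the Lebesgue measure on labels modulo translation.
Given these data, each edge carries an independent Brownian bridge $b_e$ of duration $L_e$ joining the labels of its ends.
Each side carries an independent forest, coded by a Brownian first-passage bridge from $0$ to $-L_i$ of duration $a_i$.
Labels evolve along the trees of this forest as Brownian motions started from the values of $b_e$.
We call these trees \emph{subtrees}, and we call \emph{skeleton} the scheme together with the paths $b_e$.
Reading the labels around the face gives a continuous function $(Z_t)_{0\leq t\leq\cV}$, where $\cV:=\sum_ia_i$.

Conditioned on $\cV=1$, this is the scaling limit of the labelled one-face map associated with a uniform pointed quadrangulation, once the root is forgotten \cite{Bet10}.
Along a subsequence, the graph distances converge jointly with it to a pseudo-distance $d$ on $[0,\cV]$.
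The quotient space is the Brownian surface, and $\Vol$ is the image of the Lebesgue measure.
We only use three properties of $d$.
\begin{enumerate}[label=(D\arabic*)]
\item The origin $o$ is the point where $Z$ is minimal, and $d(o,t)=Z_t-\min Z$.
\item For $s<t$, we have $d(s,t)\leq Z_s+Z_t-2\min_{[s,t]}Z$.
\item If $t$ lies in the time interval of a subtree whose root has label $\ell$, and $s$ does not, then $d(s,t)\geq Z_t-\ell$.
\end{enumerate}
The first two are in \cite{Bet10}.
The third is a form of the cactus bound \cite{CLM}, and is the limit of the following discrete fact.
An edge of the quadrangulation joins a corner to the next corner whose label is smaller by one.
Labels change by at most one at each step of the contour, which enters and leaves a subtree through its root.
Hence a vertex of the subtree with label larger than $\ell$ has all its neighbours in the subtree, and a path that leaves the subtree must first go down to the label $\ell$.

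\paragraph{Randomising the area.}
By scaling, $\cV$ has a density proportional to $a^{(5g-5)/2}$ under \eqref{eq measure}.
Let $\P$ be the probability measure obtained by weighting with $e^{-\cV/32}$ and normalising.
Under $\P$, the variable $\cV$ has the Gamma law with shape $(5g-3)/2$ and rate $1/32$, and given $\cV$ we have a pointed Brownian surface of area $\cV$.
In particular,
\begin{align}\label{eq total area}
g^{-1/2}(\cV-80g)\ \text{ is tight},\qquad \P\big(\cV\notin[g,100g]\big)\leq Ce^{-cg}.
\end{align}
We have $\int_0^\infty q_L(a)e^{-a/32}\dd a=e^{-L/4}$ and $\int_0^\infty e^{-L/2}p_L(x)\dd L=e^{-|x|}$.
The law $\P$ can therefore be sampled in three steps.
\begin{enumerate}[label=(\alph*)]
\item The scheme and its labels have a density proportional to $|\Aut\mathfrak s|^{-1}\prod_ee^{-(x_e^+-x_e^-)}$.
\item Given these, the pairs $(L_e,b_e)$ are independent. The density of $L_e$ is proportional to $e^{-L/2}p_L(x_e^+-x_e^-)$, and $b_e$ is a Brownian bridge given $L_e$.
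\item Let $\mu$ be the sum of the occupation measures of the paths $b_e$, so that its total mass is $|\mu|=\sum_eL_e$. Let $b:[0,2|\mu|]\to\R$ be the label along the successive sides. Take an independent Brownian motion $X$ with drift $-1/4$, and set $I_t:=-\min_{[0,t]}X$. Given $X$, let $Y$ be the continuous centred Gaussian process with covariance $\min_{[s,t]}(X+I)$. Then
\[
\cV=\inf\{t:I_t=2|\mu|\},\qquad Z_t=b(I_t)+Y_t.
\]
\end{enumerate}
For large $g$, the time at which $I$ reaches $100g$ exceeds $100g$ with probability at least $1/2$.
So \eqref{eq total area} also gives
\begin{align}\label{eq total length}
\P(|\mu|>50g)\leq Ce^{-cg}.
\end{align}

\paragraph{The edges.}
We record some elementary properties of step (b).

\begin{lem}\label{lem edges}
Given the scheme and its labels, the following holds for each edge $e$.
\begin{enumerate}[label=(\roman*)]
\item The mean occupation measure of $b_e$ has density $s\mapsto\exp(-2\dist(s,[x_e^-,x_e^+]))$.
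\item Both $\max b_e-x_e^+$ and $x_e^--\min b_e$ are exponential variables of rate $2$.
\item For $p\geq1$, the $\mathbb L^p$ norm of $L_e$ is at most $C_p(1+x_e^+-x_e^-)$. For $u>0$, the probability that $L_e\leq u$ is at most $\sqrt u$.
\item Read from either end and up to its lifetime, $b_e$ is a Brownian motion with a drift bounded by $1$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $b_e$ go from $x$ to $y$.
It is the Doob transform, by the Green function $e^{-|\cdot-y|}$, of a Brownian motion killed at rate $1/2$.
Its drift is thus $\mathrm{sign}(y-\cdot)$, which is (iv).
Its mean occupation density at $s$ and its probability of hitting $s$ both equal $e^{-|x-s|-|s-y|+|x-y|}$, which gives (i) and (ii).
Finally, for $u<1/2$, the mean of $e^{uL_e}$ is
\[
(1-2u)^{-1/2}\exp\big(|x-y|(1-\sqrt{1-2u})\big).
\]
This is bounded when $u=1/(4+4|x-y|)$, whence the moment bound.
It also shows that $L_e$ is the sum of the square of a standard Gaussian variable and of an independent non-negative variable, whence the last claim.
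\end{proof}

\paragraph{The subtrees.}
Let $\mathbb N_s$ be the excursion measure of the Brownian snake started from $s$, and let $\sigma$ be the duration, so that $\mathbb N_s(\sigma>a)=(2\pi a)^{-1/2}$.
Set $\bN_s:=e^{-\sigma/32}\,\mathbb N_s$.
The subtrees correspond to the excursions of $X+I$.
Given the skeleton, they form a Poisson point process with intensity $4\int\mu(\dd s)\bN_s$.

For a subtree and a function $f\geq0$, write $\langle f\rangle$ for the integral of $f(Z_t)$ over its time interval.
Let $Kf(s):=\int e^{-|s-y|}f(y)\dd y$.
The moment formulas for the snake \cite[Chapter IV]{L99} and the explicit formula of Delmas \cite{Del} for its duration and maximum read
\begin{gather}
\bN_s\big(\langle f\rangle\big)=Kf(s),\qquad
\bN_s\big(\langle f_1\rangle\langle f_2\rangle\big)=4K\big(Kf_1\cdot Kf_2\big)(s),\label{eq moments}\\
\bN_s(\max Z\geq s+r)=\bN_s(\min Z\leq s-r)=\frac{3}{8\sinh^2(r/2)},\qquad r>0.\label{eq hitting}
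\end{gather}
We shall use \eqref{eq moments} in two cases.
First, $K\mathbf 1_{(-\infty,x]}(s)=k(x-s)$, where $k(u):=\int_{-\infty}^ue^{-|v|}\dd v$.
Since $k(u)$ lies between $\min(1,e^u)$ and $2\min(1,e^u)$, we get
\begin{align}\label{eq second moment}
\bN_s\big(\langle\mathbf 1_{(-\infty,x]}\rangle^2\big)\leq Ck(x-s).
\end{align}
Second, let $\theta\in(0,1)$, $f_\pm(s):=e^{\pm\theta s}$ and $\kappa:=2/(1-\theta^2)$. Then
\begin{align}\label{eq exponential moments}
\bN_s\big(\langle f_\pm\rangle\big)=\kappa f_\pm(s),\qquad \bN_s\big(\langle f_+\rangle\langle f_-\rangle\big)=8\kappa^2.
\end{align}

\paragraph{Ordering the vertices.}
Number the vertices of the scheme so that their labels are $x_1<\dots<x_m$, and fix the translation by $x_{m/2}=0$.
Number the half-edges around the $j$-th vertex $3j-2,3j-1,3j$, counterclockwise from a uniformly chosen one.
The edges then define a perfect matching $\alpha$ of $\{1,\dots,3m\}$.
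Let $\xi_i=1$ if $i$ is matched to a larger integer, and $\xi_i=-1$ otherwise.
Then
\[
c_j:=\xi_1+\dots+\xi_{3j}
\]
is the number of edges joining the first $j$ vertices to the others.
We have $c_0=c_m=0$ and, by connectedness, $c_j\geq1$ for $0<j<m$.

The weight in step (a) involves $\sum_e(x_e^+-x_e^-)=\sum_jc_j(x_{j+1}-x_j)$, and each matching comes from exactly $|\Aut\mathfrak s|$ numberings.
Therefore, for every matching $\alpha$ that gives a map with one face,
\begin{align}\label{eq law matching}
\P(\alpha)=\frac1{\cN_g}\prod_{j=1}^{m-1}\frac1{c_j},
\end{align}
where $\cN_g$ is the normalising constant.
Moreover, given $\alpha$, \emph{the gaps $x_{j+1}-x_j$ are independent exponential variables of rates $c_j$}.

\begin{lem}\label{lem partition function}
It holds that $\cN_g\geq cm^{-3}(30m/e)^{m/2}$.
\end{lem}

\begin{proof}
The number of rooted maps of genus $g$ with $n$ edges is equivalent to $t_gn^{5(g-1)/2}12^n$ for a constant $t_g>0$.
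In \cite{CMS} (see also \cite{Bet10}), $t_g$ is expressed as a sum of the products $\prod c_j^{-1}$ over rooted schemes and orderings of their vertices.
That sum equals $(12g-6)3^{-m}\cN_g$, and the formula reads
\[
t_g=\frac{3^{2-3g}\,2^{8-11g}}{\Gamma((5g-3)/2)}\,\cN_g.
\]
On the other hand, the numbers $\tau_g:=2^{5g-2}\Gamma((5g-1)/2)\,t_g$ satisfy $\tau_1=1/3$ and the Painlev\'e I recurrence
\[
\tau_{g+1}=\frac{25g^2-1}{3}\,\tau_g+\frac12\sum_{h=1}^g\tau_h\tau_{g+1-h},
\]
see \cite{BGR}, or the introduction of \cite{C19} for this normalisation.
Dropping the last sum gives $\tau_g\geq c(25/3)^g((g-1)!)^2$. Hence
\[
\cN_g=\frac{3^{3g-2}\,2^{6g-5}}{5g-3}\,\tau_g\geq cg^{-3}\,120^{2g}(g!)^2\geq cg^{-3}(120g/e)^{2g}.
\]
The claim follows since $m\leq4g$.
\end{proof}

\section{Main results}

In the statements of this section, the surface has genus $g$ and area exactly $80g$.
In other words, we multiply the distances in the surface of unit area by $(80g)^{1/4}$.
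Let $A(t)$ be the area of the closed ball of radius $t$ centred at $o$, and let
\[
\rho:=\inf\{t:A(t)\geq40g\}
\]
be the median distance to the origin.
The eccentricity of a point $u$ is $\ecc(u):=\max_vd(u,v)$.
The diameter and the radius of the surface are $\diam:=\max_u\ecc(u)$ and $\rad:=\min_u\ecc(u)$.
Let $F(x):=1/(1+e^{-x})$, and let $G_1,G_2,G_3$ be independent Gumbel variables, with distribution function $\exp(-e^{-x})$.

\begin{thm}\label{thm area}
For every $\delta>0$,
\[
\lim_{T\to\infty}\ \limsup_{g\to\infty}\ \P\left(\sup_{t\geq T}\left|\frac{A(t)}{80g\,F(t-\rho)}-1\right|>\delta\right)=0.
\]
Moreover, as $g\to\infty$,
\[
\big(\rho-\log(120g),\ \ecc(o)-\rho-\log(120g)\big)\xrightarrow{\ (d)\ }(G_1,G_2).
\]
\end{thm}

The variable $W$ of the introduction is $120g\,e^{-\rho}$.
When both $t$ and $\log g-t$ are large, the theorem gives $A(t)\approx\frac23We^t$.
Exponential growth with a random prefactor is also the behaviour of hulls in Budzinski's hyperbolic Brownian plane \cite{Bud}.

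\begin{thm}\label{thm distances}
Let $o'$ be a second point sampled from the normalised area measure, independently of $o$. As $g\to\infty$,
\begin{enumerate}[label=(\roman*)]
\item $d(o,o')-\log(120g)$ converges in distribution to $G_1+G_2-G_3$;
\item $\ecc(o)-2\log(120g)$ converges in distribution to $G_1+G_2$;
\item $\diam/\log g\to3$ and $\rad/\log g\to2$ in probability.
\end{enumerate}
\end{thm}

Parts (i) and (ii) follow at once from Theorem \ref{thm area}.
Indeed, given the pointed surface, $d(o,o')$ has distribution function $A/(80g)$, and $F$ is the distribution function of $G_2-G_3$.
Part (iii) involves exceptional points and is proved in Section 5.

\section{Area near the origin}

In Sections 4 and 5 we work with the random area $\cV$ of Section 2, except in the last step of the proof of Theorem \ref{thm area}.

\subsection{Behaviour of the scheme}

Define
\[
\varphi(x):=\cosh^{-2}(x/2)=4F'(x),\qquad \varpi(x):=\tfrac{15}{32}\,\varphi(x)^3.
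\]
The function $\varpi$ is a probability density. Let $\Pi$ be its distribution function.
Set $\gamma:=\varpi\circ\Pi^{-1}$, with $\gamma(0)=\gamma(1)=0$, and note that $\gamma'(u)=-3\tanh(\Pi^{-1}(u)/2)$.
We introduce the quantiles
\[
y_j:=\Pi^{-1}\Big(\frac{j-1/2}{m}\Big),\qquad1\leq j\leq m.
\]
They satisfy $y_{m+1-j}=-y_j$. Since $\Pi(x)\geq ce^{3x}$ for $x\leq0$ and $\Pi(x)\leq Ce^{3x}$, we also have
\begin{align}\label{eq quantiles}
c\,(j/m)^{1/3}\leq e^{y_j}\leq C(j/m)^{1/3},\qquad j\leq m/2.
\end{align}
Let $\Q$ be the law under which $\xi_1,\dots,\xi_{3m}$ are independent signs, with $\Q(\xi_i=-1)=F(y_j)$ for $i\in\{3j-2,3j-1,3j\}$.

\begin{lem}\label{lem domination}
There exists a constant $C$ such that, for all $g$ and all $w\in\{-1,1\}^{3m}$,
\[
\P(\xi=w)\leq m^C\,\Q(\xi=w).
\]
\end{lem}

\begin{proof}
Let $h_i:=w_1+\dots+w_i$ and $c_j:=h_{3j}$.
We may assume that $h\geq0$, that $h_{3m}=0$, and that $c_j\geq1$ for $0<j<m$.
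We bound \eqref{eq law matching} by summing over all matchings with signs $w$, whatever their number of faces.

At a down step $i$, there are $h_{i-1}$ possible partners for $i$.
The path $h$ crosses each level as many times upwards as downwards, so the number of matchings is
\[
\prod_{i:\,w_i=-1}h_{i-1}=\prod_{i=1}^{3m}\max(h_{i-1},h_i)^{1/2}\leq3^{3/2}\prod_{j=1}^{m-1}(c_j+3)^{3/2}.
\]
For $x\geq1$ we have $(x+3)^3/x^2\leq x+63$. Thus
\begin{align}\label{eq concave}
\cN_g\,\P(\xi=w)\leq6\prod_{j=1}^{m-1}(c_j+63)^{1/2}.
\end{align}

Let $\delta_j:=y_{j+1}-y_j$.
We apply the inequality $x\leq\delta_j^{-1}e^{\delta_jx-1}$ to the $j$-th factor.
The product in \eqref{eq concave} is then at most
\[
e^{-(m-1)/2}\,e^{63y_m}\,\exp\Big(\frac12\sum_{j=1}^{m-1}c_j\delta_j\Big)\prod_{j=1}^{m-1}\delta_j^{-1/2}.
\]
Summation by parts, using $c_0=c_m=0$, gives
\[
\exp\Big(\frac12\sum_{j=1}^{m-1}c_j\delta_j\Big)
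=\exp\Big(-\frac12\sum_{j=1}^my_j(c_j-c_{j-1})\Big)
=\Q(\xi=w)\prod_{j=1}^m\big(2\cosh(y_j/2)\big)^3.
\]
By the mean value theorem, $\delta_j^{-1}=m\varpi(z_j)$ for some $z_j\in(y_j,y_{j+1})$.
As $\varpi$ is even, decreasing on $\R_+$ and bounded by $1$, it follows that
\[
\prod_{j=1}^{m-1}\delta_j^{-1}\leq m^{m-1}\prod_{j=2}^{m-1}\varpi(y_j).
\]
Now $\varpi(y)^{1/2}(2\cosh(y/2))^3=\sqrt{30}$ for every $y$.
Collecting these bounds and using $e^{y_m}\leq Cm^{1/3}$, we obtain
\[
\cN_g\,\P(\xi=w)\leq m^C\,(30m/e)^{m/2}\,\Q(\xi=w).
\]
Lemma \ref{lem partition function} concludes the proof.
\end{proof}

\begin{lem}\label{lem good event}
There exist $j_0\geq1$ and $u_0\in(0,1/4)$ such that the event
\[
\cG:=\Big\{\max_{j\leq m}|c_j-m\gamma(j/m)|\leq m^{2/3}\Big\}\cap\Big\{\min(c_j,c_{m-j})\geq2j\ \text{ for all }j_0\leq j\leq u_0m\Big\}
\]
has probability $1-O(g^{-3})$ under $\P$.
\end{lem}

\begin{proof}
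Under $\Q$, the mean of $c_j$ is $\sum_{i\leq j}\gamma'((i-1/2)/m)$.
This equals $m\gamma(j/m)+O(1)$, because $\gamma'$ is monotone and bounded.
By Hoeffding's inequality, the first condition fails with $\Q$-probability at most $Cm\exp(-cm^{1/3})$.

If $c_j<2j$, then more than $j/2$ of the first $3j$ signs are negative.
For $j\leq m/2$, the bound $F(y)\leq e^y$ and \eqref{eq quantiles} give
\[
\Q(c_j<2j)\leq2^{3j}\big(C(j/m)^{1/3}\big)^{j/2}\leq(C_1j/m)^{j/6}.
\]
Choose $u_0<1/4$ with $C_1u_0\leq1/2$.
Treating $j\leq\sqrt m$ and $j>\sqrt m$ separately, we see that the sum over $j_0\leq j\leq u_0m$ is $O(m^{-j_0/12})$.
Under $\P$, the variable $c_{m-j}$ is the opposite of the sum of the last $3j$ signs, and this quantity obeys the same bound under $\Q$ by symmetry.
It remains to take $j_0$ large and to apply Lemma \ref{lem domination}.
\end{proof}

On $\cG$ and for large $g$, we also have $c_j\geq cm$ for $u_0m\leq j\leq(1-u_0)m$.
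We now turn to the labels.

\begin{lem}\label{lem labels}
\begin{enumerate}[label=(\roman*)]
\item For $\theta\in(0,1)$ and large $g$, we have $\E\big(\sum_je^{\theta|x_j|}\,\big|\,\alpha\big)\leq C_\theta m$ on $\cG$.
\item The variables $m^{-1}\sum_je^{3|x_j|/2}$ are tight.
\item There exists $R_0$ such that, with probability $1-O(g^{-3})$, we have $x_m-x_1\leq\log^2g$ and at least $m/2$ labels lie in $[-R_0,R_0]$.
\item The measures $m^{-1}\sum_e\delta_{x_e^\pm}$ converge weakly, in probability, to the measures with densities $\frac32\varpi(x)(1\pm\tanh(x/2))$.
\end{enumerate}
\end{lem}

\begin{proof}
We condition on $\alpha$ and assume that $\cG$ holds.
For $0<\theta\leq3/2$ and $j_0\leq j\leq m/2$,
\[
\E\big(e^{\theta|x_j|}\,\big|\,\alpha\big)=\prod_{i=j}^{m/2-1}\Big(1-\frac\theta{c_i}\Big)^{-1}\leq C(m/j)^{\theta/2}.
\]
The same bound holds for $x_{m+1-j}$, and its sum over $j$ is at most $Cm$.
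There remain the $j_0-1$ gaps at each end, whose rates are at least $1$.
Their sum is tight and has bounded exponential moments of every order $\theta<1$.
This proves (i) and (ii).

The first part of (iii) follows from (i) and Markov's inequality.
The second part is a Chernoff bound, as the gaps between the middle $\lceil m/2\rceil$ labels have rates at least $cm$.

For (iv), fix $u\in(0,1)$.
Given $\alpha$, the variance of $x_{\lfloor um\rfloor}$ is $O(1/m)$, and its mean converges to $\int_{1/2}^u\dd v/\gamma(v)=\Pi^{-1}(u)$.
Among the first $j$ vertices, there are $(3j+c_j)/2$ lower ends of edges and $(3j-c_j)/2$ upper ends.
So $m^{-1}\#\{e:x_e^\pm\leq x\}$ converges in probability to $(3\Pi(x)\mp\varpi(x))/2$.
We conclude using $\varpi'(x)=-3\tanh(x/2)\varpi(x)$.
\end{proof}

\subsection{Behaviour of the skeleton}

\begin{lem}\label{lem skeleton}
\begin{enumerate}[label=(\roman*)]
\item The variables $g^{-1}\int e^{3|s|/2}\mu(\dd s)$ and $g^{-1}\exp(\frac32\max|b|)$ are tight.
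\item The measure $g^{-1}\mu$ converges weakly, in probability, to $\frac{15}4\varphi(s)^2\dd s$.
\item With $R:=R_0+1$, we have $\mu([-R,R])\geq cg$ with probability $1-O(g^{-3})$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) By Lemma \ref{lem edges}(i) and (ii), both variables have conditional mean at most $Cg^{-1}\sum_je^{3|x_j|/2}$ given the labelled scheme.
We then apply Lemma \ref{lem labels}(ii).

(ii) By (i), it is enough to consider $\mu(f)$ for $f$ continuous with compact support.
Given the labelled scheme, its variance is at most $C\sum_e(1+x_e^+-x_e^-)^2$ by Lemma \ref{lem edges}(iii).
This is of order $g$ in probability, by Lemma \ref{lem labels}(ii).
By Lemma \ref{lem edges}(i), its mean is
\[
\sum_e\int f(s)\Big(e^{-2(x_e^--s)_+}+e^{-2(s-x_e^+)_+}-1\Big)\dd s.
\]
Each term is the sum of a bounded continuous function of $x_e^-$ and of one of $x_e^+$.
By Lemma \ref{lem labels}(iv), the mean divided by $m$ converges to the integral of $f$ against
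\[
\frac{15}{32}\Big(\varphi(s)^3+\frac32H(s)+\frac32H(-s)\Big),\qquad
H(s):=\int_{-\infty}^se^{-2(s-y)}\varphi(y)^3\big(1+\tanh(y/2)\big)\dd y.
\]
The three terms come from the edges that straddle $s$, lie below $s$ and lie above $s$.
Differentiating, one checks that $H(s)=\frac13\varphi(s)^2(1+\tanh(s/2))^2$.
Since $\varphi(s)=1-\tanh^2(s/2)$, the limiting density is $\frac{15}{16}\varphi^2$.
This proves (ii), as $m\sim4g$.

(iii) On the event of Lemma \ref{lem labels}(iii), at least $3m/4$ edges have an end in $[-R_0,R_0]$.
By Lemma \ref{lem edges}(iii) and (iv), each of them spends a time at least $c$ in $[-R,R]$ with probability at least $1/2$, independently of the others.
Hoeffding's inequality gives the claim.
\end{proof}

The next lemma will allow us to pass from extreme labels to areas.

\begin{lem}\label{lem modulus}
Fix $\epsilon\in(0,1)$. Let $\mathcal H_\epsilon$ be the event that $\cV\in[g,100g]$ and that $|Z_s-Z_t|\leq1$ whenever $|s-t|\leq g^{-\epsilon}$.
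Then $\P(\mathcal H_\epsilon)=1-O(g^{-3})$.
On $\mathcal H_\epsilon$, every closed ball of radius $2$ has area at least $g^{-\epsilon}$.
\end{lem}

\begin{proof}
The last statement follows from (D2).
For the first one, let $\delta:=g^{-\epsilon}$ and recall that $Z=b(I)+Y$.
By \eqref{eq total area} and \eqref{eq total length}, we may assume that $\cV\in[g,100g]$ and $|\mu|\leq50g$.
Each of the following three properties then holds outside an event of probability $O(g^{-3})$.

First, $I$ and $Y$ vary by at most $\delta^{1/5}$ on every subinterval of $[0,100g]$ of length $\delta$.
Indeed, for every $p$, their increments over a time $h\leq2$ have $p$-th moment at most $C_ph^{p/4}$.
By Kolmogorov's criterion, their H\"older constants of exponent $9/40$ on the intervals $[i,i+2]$ have bounded moments of all orders.
A union bound shows that all these constants are smaller than $\delta^{-1/40}$.

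Second, every $b_e$ varies by at most $\delta^{1/15}$ on every interval of length $\delta^{1/5}$.
This follows from Lemma \ref{lem edges}(iv), the Gaussian tail bound and a union bound.

Third, for some integer $N=N(\epsilon)$, there are no $N$ consecutive sides all shorter than $\delta^{1/5}$.
Such sides belong to at least $N/2$ distinct edges, so by Lemma \ref{lem edges}(iii) the probability of failure is at most $3m\,\delta^{N/20}$.

When all three hold, an interval of length $\delta^{1/5}$ meets at most $N+2$ sides.
So $Z$ varies by at most $(N+2)\delta^{1/15}+\delta^{1/5}$ on intervals of length $\delta$, which is less than $1$ for large $g$.
\end{proof}

\subsection{Proof of Theorem \ref{thm area}}

We first look at the area below a given level, and then at the extreme labels.
The function $\varphi$ solves $\varphi-\varphi''=\frac32\varphi^2$, and $K$ is twice the inverse of the operator $f\mapsto f-f''$. Hence
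\begin{align}\label{eq soliton}
K\varphi^2=\tfrac43\,\varphi,\qquad\int e^{\pm s}\varphi(s)^2\dd s=\tfrac{16}3,
\end{align}
where the second identity is read from the behaviour of the first one at $\pm\infty$.
Let $a(x)$ be the Lebesgue measure of $\{t\leq\cV:Z_t\leq x\}$.

\begin{lem}\label{lem profile}
For every $\delta>0$ there exists $C_\delta$ such that, for all $T>0$,
\[
\limsup_{g\to\infty}\ \P\left(\sup_{x\geq T-\log g}\left|\frac{a(x)}{80g\,F(x)}-1\right|>\delta\right)\leq C_\delta e^{-T}.
\]
\end{lem}

\begin{proof}
By \eqref{eq moments} and \eqref{eq second moment}, given the skeleton, $a(x)$ has mean
\[
M(x):=4\int k(x-s)\mu(\dd s)
\]
and variance at most $CM(x)$.
The functions $s\mapsto k(x-s)/F(x)$ and their derivatives are bounded by $4e^{|s|}$, uniformly in $x$.
So Lemma \ref{lem skeleton}(i) and (ii) show that, in probability and uniformly in $x\in\R$,
\[
\frac{M(x)}{gF(x)}\longrightarrow\frac{15}{F(x)}\int_{-\infty}^xK\varphi^2(y)\,\dd y=80,
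\]
where we used \eqref{eq soliton} and $\varphi=4F'$.

Fix $\beta\in(0,1)$ and define $s_i\in(-\infty,\infty]$ by $F(s_i)=(1+\beta)^{-i}$ for $i\geq0$.
We keep the indices $i$ up to the first one for which $s_i\leq T-\log g$.
For large $g$, they all satisfy $gF(s_i)\geq e^T/4$.
On the event that $M\geq gF$, Chebyshev's inequality bounds the conditional probability that $|a(s_i)/M(s_i)-1|>\beta$ for one of them by
\[
\sum_i\frac{C}{\beta^2gF(s_i)}\leq C_\beta e^{-T}.
\]
Since $a$ is non-decreasing, the lemma follows by taking $\beta$ small enough.
\end{proof}

\begin{lem}\label{lem extremes}
The pair $(-\min Z-\log(120g),\ \max Z-\log(120g))$ converges in distribution to $(G_1,G_2)$.
\end{lem}

\begin{proof}
Fix $t_\pm\in\R$ and set $r_\pm:=\log(120g)+t_\pm$.
By Lemma \ref{lem skeleton}(i), we may assume that $\max|b|\leq0.7\log g$.
Given the skeleton, the number of subtrees that reach the level $\pm r_\pm$ is a Poisson variable. By \eqref{eq hitting}, its mean is
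\[
\nu_\pm=\frac32\int\frac{\mu(\dd s)}{\sinh^2((r_\pm\mp s)/2)}=(6+o(1))\,e^{-r_\pm}\int e^{\pm s}\mu(\dd s).
\]
By Lemma \ref{lem skeleton} and \eqref{eq soliton}, $g^{-1}\int e^{\pm s}\mu(\dd s)\to20$ in probability.
Hence $\nu_\pm\to e^{-t_\pm}$.

Let $\nu_0$ be the conditional mean number of subtrees that reach both levels.
The conditional probability that $-r_-<\min Z$ and $\max Z<r_+$ equals $\exp(-\nu_+-\nu_-+\nu_0)$.
It remains to show that $\nu_0\to0$ in probability, or equivalently that the probability that such a subtree exists tends to $0$.

Take $\theta=0.9$ and $\epsilon=0.1$.
On $\mathcal H_\epsilon$, such a subtree spends a time at least $g^{-\epsilon}$ within distance $1$ of each of the two levels.
It therefore satisfies $\langle f_+\rangle\langle f_-\rangle\geq cg^{2\theta-2\epsilon}=cg^{1.6}$.
But by \eqref{eq exponential moments}, the sum of $\langle f_+\rangle\langle f_-\rangle$ over all subtrees has conditional mean $32\kappa^2|\mu|$.
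We conclude by \eqref{eq total length} and Markov's inequality.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm area}]
Set $\rho_0:=-\min Z$.
By (D1), the ball of radius $t$ around $o$ has area $a(t-\rho_0)$, and $\ecc(o)=\rho_0+\max Z$.
Since $\rho_0-\log g$ is tight, Lemmas \ref{lem profile} and \ref{lem extremes} give both statements for the surface of area $\cV$, with $\rho_0$ in place of $\rho$.

To obtain the surface of area $80g$, we multiply distances by $\vartheta:=(80g/\cV)^{1/4}$ and areas by $\vartheta^4$.
By \eqref{eq total area}, $g^{1/2}(\vartheta-1)$ is tight.
So $\ecc(o)$ changes by $o(1)$ in probability.
Moreover, $F(t/\vartheta-\rho_0)/F(t-\rho_0)\to1$ in probability, uniformly in $t\geq0$.
For $t\leq\log^2g$ this holds because $\log F$ is $1$-Lipschitz, and for $t\geq\log^2g$ because both terms tend to $1$.
Both statements thus hold for the surface of area $80g$, still with $\rho_0$.
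The first one implies that $\rho-\rho_0\to0$ in probability, since $F$ is strictly increasing and $F(0)=1/2$.
We can therefore replace $\rho_0$ by $\rho$.
\end{proof}

\section{Distances between exceptional points}

This section contains the proof of Theorem \ref{thm distances}(iii).
By \eqref{eq total area}, it is enough to consider the surface of area $\cV$.
Given the surface, the origin has law $\Vol/\cV$.
So if $B$ is a set of points defined in terms of the surface alone, Markov's inequality gives
\begin{align}\label{eq rerooting}
\P(\Vol(B)\geq v)\leq Ce^{-cg}+\frac{100g}{v}\,\P(o\in B),\qquad v>0.
\end{align}
To control all points, we thus need estimates at the origin that fail with probability much smaller than $1/g$.

\subsection{The upper bound}

Let $\cG'$ be the intersection of $\cG$ with $\{x_m-x_1\leq\log^2g\}$.
It has probability $1-O(g^{-3})$.

\begin{lem}\label{lem two points}
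For $\theta\in(0,1)$, set $J:=\int_0^\cV\int_0^\cV e^{\theta(Z_s-Z_t)}\dd s\,\dd t$. For large $g$,
\[
\E(J\mathbf 1_{\cG'})\leq C_\theta\,g^2\log^4g.
\]
\end{lem}

\begin{proof}
By \eqref{eq exponential moments}, the mean of $J$ given the skeleton is
\[
16\kappa^2\mu(f_+)\mu(f_-)+32\kappa^2|\mu|.
\]
By Lemma \ref{lem edges}(iii), the second term contributes $O(g\log^2g)$ on $\cG'$.
For the first one, we write
\[
\mu(f_+)\mu(f_-)\leq\sum_{e,e'}L_eL_{e'}\,e^{\theta\max b_e}\,e^{-\theta\min b_{e'}}.
\]
We apply H\"older's inequality to the four factors, with an exponent $p\in(2,2/\theta)$ for each of the last two.
This is valid whether or not $e=e'$.
By Lemma \ref{lem edges}(ii) and (iii), the mean of the sum given the labelled scheme is at most
\[
C_\theta(1+x_m-x_1)^2\Big(\sum_je^{\theta(x_j)_+}\Big)\Big(\sum_je^{\theta(-x_j)_+}\Big).
\]
Since $x_{m/2}=0$, the two sums depend on disjoint sets of gaps, and are independent given $\alpha$.
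Lemma \ref{lem labels}(i) concludes the proof.
\end{proof}

\begin{proof}[Proof of the upper bounds in Theorem \ref{thm distances}(iii)]
For the radius, we use $\rad\leq\ecc(o)$ and part (ii).
For the diameter, fix $\eta>0$ and choose $\theta,\epsilon\in(0,1)$ such that $\theta(3+\eta)>3+4\epsilon$.
Let $B$ be the set of points with eccentricity at least $(3+\eta)\log g$.

On $\mathcal H_\epsilon$, the process $Z$ spends a time at least $g^{-\epsilon}$ within distance $1$ of its maximum, and likewise for its minimum.
Hence $J\geq g^{-2\epsilon}e^{\theta(\ecc(o)-2)}$ on this event.
Lemmas \ref{lem modulus} and \ref{lem two points} then give
\[
\P(o\in B)\leq O(g^{-3})+C_\theta\,g^{2+2\epsilon-\theta(3+\eta)}\log^4g=O(g^{-1-2\epsilon}).
\]
By \eqref{eq rerooting}, $\P(\Vol(B)\geq g^{-\epsilon})\to0$.
But if $\diam\geq(3+\eta)\log g+2$, then $B$ contains a closed ball of radius $2$, because $\ecc$ is $1$-Lipschitz.
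On $\mathcal H_\epsilon$ such a ball has area at least $g^{-\epsilon}$, so this happens with probability tending to $0$.
\end{proof}

\subsection{The lower bound}

The surface has thin tentacles of length close to $\log g$.
We show that from the tip of one of them, it takes a further distance close to $2\log g$ to reach the farthest point.
For a point $u$, let $\lambda(u)$ be the supremum of the radii $t\geq0$ such that the ball of radius $t$ around $u$ has area at most $\log^2g$.
Fix $\eta\in(0,1)$, set $r:=(1-\eta)\log g$, and recall $R$ from Lemma \ref{lem skeleton}.

\begin{lem}\label{lem tentacles}
With probability $1-O(g^{-3})$, both of the following hold:
\begin{enumerate}[label=(\roman*)]
\item the set of points $u$ with $\lambda(u)\geq r$ has area at least $1/4$;
\item $\ecc(o)\geq\lambda(o)+2r-2R$.
\end{enumerate}
\end{lem}

\begin{proof}
For a subtree with root label $s$, let $U:=\langle\mathbf 1_{(-\infty,s-r]}\rangle$.
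By \eqref{eq moments}, \eqref{eq hitting} and \eqref{eq second moment}, for large $g$,
\[
\bN_s(U)=e^{-r},\qquad\bN_s(U>0)\leq2e^{-r},\qquad\bN_s(U^2)\leq Ce^{-r}.
\]
The first two bounds give $\bN_s(U\mathbf 1_{\{U\geq1/4\}})\geq e^{-r}/2$.
The Cauchy--Schwarz inequality then yields $\bN_s(U\geq1/4)\geq ce^{-r}$.

Say that a subtree with root label $s\in[-R,R]$ is \emph{deep} if $U\geq1/4$, and \emph{tall} if $\langle\mathbf 1_{[s+r,\infty)}\rangle\geq1/4$.
On the event of Lemma \ref{lem skeleton}(iii), the numbers of deep and of tall subtrees are Poisson variables with means at least $cg^\eta$, given the skeleton.
The mean number of subtrees with $\sigma>\log^2g$ is at most $4|\mu|\exp(-\frac1{32}\log^2g)$.
Using \eqref{eq total length}, we see that with probability $1-O(g^{-3})$ there are at least $cg^\eta$ deep subtrees, at least one tall subtree, and no subtree with area larger than $\log^2g$.
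We argue on this event.

Take a tall subtree, with root label $s$, and a point $u$ in it with label at least $s+r$.
By (D3), the open ball of radius $r$ around $u$ is contained in this subtree.
So $\lambda(u)\geq r$, which proves (i).

The deep subtrees show that $a(R-r)>\log^2g$ for large $g$.
By (D1), this gives $\lambda(o)\leq R-r-\min Z$.
The tall subtree shows that $\max Z\geq r-R$.
Adding the two inequalities gives (ii).
\end{proof}

\begin{proof}[Proof of the lower bounds in Theorem \ref{thm distances}(iii)]
Let $B$ be the set of points $u$ such that $\ecc(u)<\lambda(u)+2r-2R$.
By Lemma \ref{lem tentacles}(ii) and \eqref{eq rerooting}, we have $\Vol(B)<1/g$ with probability tending to $1$.
Lemma \ref{lem tentacles}(i) then provides a point $u\notin B$ with $\lambda(u)\geq r$. Thus
\[
\diam\geq\ecc(u)\geq3r-2R.
\]
Moreover, on $\mathcal H_{1/2}$, every closed ball of radius $2$ contains a point outside $B$.
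This gives $\rad\geq2r-2R-2$.
Since $\eta$ is arbitrary, the proof is complete.
\end{proof}

\begin{rem}
We only obtain the first order for the diameter.
The analogy with the complete graph suggests that $\diam-3\log(120g)$ converges to the law found for that model by Bhamidi and van der Hofstad \cite{BvdH}.
A proof would require the joint law of the distances between several tentacles, which an encoding from a single origin does not directly give.
\end{rem}

\section{Application to random maps}

\paragraph{Quadrangulations with slowly growing genus.}
Let $\mathfrak q_{n,g}$ be a uniform rooted bipartite quadrangulation of genus $g$ with $n$ faces.
Endow it with its graph distance multiplied by $(90g/n)^{1/4}$, and let $o,o'$ be two independent uniform vertices.

\begin{prop}\label{prop maps}
There exists a sequence $(n_0(g))_{g\geq1}$ such that the three conclusions of Theorem \ref{thm distances} hold for $\mathfrak q_{n,g}$ whenever $g\to\infty$ with $n\geq n_0(g)$.
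\end{prop}

\begin{proof}
We have $(90g/n)^{1/4}=(80g)^{1/4}(9/(8n))^{1/4}$.
For fixed $g$, the Gromov--Hausdorff--Prokhorov convergence recalled in Section 2 therefore implies that the vector $(d(o,o'),\ecc(o),\diam,\rad)$ converges in distribution to its analogue for the Brownian surface of area $80g$.
It suffices to choose $n_0(g)$ so that the Prokhorov distance between the two laws is at most $1/g$ for $n\geq n_0(g)$.
\end{proof}

\paragraph{Comparison with the linear regime.}
In terms of the unscaled graph distance, Proposition \ref{prop maps} says that the typical distance, the radius and the diameter of $\mathfrak q_{n,g}$ are equivalent to one, two and three times
\[
\Big(\frac{n}{90g}\Big)^{1/4}\log g.
\]
The argument gives no bound on $n_0(g)$, although we expect these equivalents to hold whenever $g\to\infty$ and $g/n\to0$.
When $g$ is proportional to $n$, as in \cite{BCL}, the labels are integers and the scheme has vertices of all degrees.
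Extending the method to that regime would require an analogue of Lemma \ref{lem domination} for such schemes.

\begin{thebibliography}{99}

\bibitem{BGR}
E.~A. Bender, Z.~Gao, and L.~B. Richmond.
\newblock The map asymptotics constant $t_g$.
\newblock {\em Electron. J. Combin.}, 15:R51, 2008.

\bibitem{Bet10}
J.~Bettinelli.
\newblock Scaling limits for random quadrangulations of positive genus.
\newblock {\em Electron. J. Probab.}, 15:1594--1644, 2010.

\bibitem{BM}
J.~Bettinelli and G.~Miermont.
\newblock Compact Brownian surfaces II. Orientable surfaces.
\newblock {\em arXiv:2212.12511}, 2022.

\bibitem{BvdH}
S.~Bhamidi and R.~van~der Hofstad.
\newblock Diameter of the stochastic mean-field model of distance.
\newblock {\em Combin. Probab. Comput.}, 26:797--825, 2017.

\bibitem{BLZ}
E.~Br\'ezin, J.-C. Le~Guillou, and J.~Zinn-Justin.
\newblock Perturbation theory at large order, I and II.
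\newblock {\em Phys. Rev. D}, 15:1544--1564, 1977.

\bibitem{Bud}
T.~Budzinski.
\newblock The hyperbolic Brownian plane.
\newblock {\em Probab. Theory Related Fields}, 171:503--541, 2018.

\bibitem{BCL}
T.~Budzinski, G.~Chapuy, and B.~Louf.
\newblock Distances and isoperimetric inequalities in random triangulations of high genus.
\newblock {\em arXiv:2311.04005}, 2023.

\bibitem{BL}
T.~Budzinski and B.~Louf.
\newblock Local limits of uniform triangulations in high genus.
\newblock {\em Invent. Math.}, 223:1--47, 2021.

\bibitem{C10}
G.~Chapuy.
\newblock The structure of unicellular maps, and a connection between maps of positive genus and planar labelled trees.
\newblock {\em Probab. Theory Related Fields}, 147:415--447, 2010.

\bibitem{C19}
G.~Chapuy.
\newblock On tessellations of random maps and the $t_g$-recurrence.
\newblock {\em Probab. Theory Related Fields}, 174:477--500, 2019.

\bibitem{CMS}
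G.~Chapuy, M.~Marcus, and G.~Schaeffer.
\newblock A bijection for rooted maps on orientable surfaces.
\newblock {\em SIAM J. Discrete Math.}, 23:1587--1611, 2009.

\bibitem{CLM}
N.~Curien, J.-F. Le~Gall, and G.~Miermont.
\newblock The Brownian cactus I. Scaling limits of discrete cactuses.
\newblock {\em Ann. Inst. Henri Poincar\'e Probab. Stat.}, 49:340--373, 2013.

\bibitem{Del}
J.-F. Delmas.
\newblock Computation of moments for the length of the one dimensional ISE support.
\newblock {\em Electron. J. Probab.}, 8, 2003.

\bibitem{Ged}
F.~G. Ged.
\newblock Intrinsic area near the origin for self-similar growth-fragmentations and related random surfaces.
\newblock arXiv preprint, 2019.

\bibitem{Gui}
E.~Guitter.
\newblock Distance statistics in large toroidal maps.
\newblock {\em J. Stat. Mech.}, P04018, 2010.

\bibitem{J99}
S.~Janson.
\newblock One, two and three times $\log n/n$ for paths in a complete graph with random weights.
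\newblock {\em Combin. Probab. Comput.}, 8:347--361, 1999.

\bibitem{L99}
J.-F. Le~Gall.
\newblock {\em Spatial branching processes, random snakes and partial differential equations}.
\newblock Birkh\"auser, Basel, 1999.

\bibitem{L13}
J.-F. Le~Gall.
\newblock Uniqueness and universality of the Brownian map.
\newblock {\em Ann. Probab.}, 41:2880--2960, 2013.

\bibitem{L22}
J.-F. Le~Gall.
\newblock The volume measure of the Brownian sphere is a Hausdorff measure.
\newblock {\em arXiv:2105.05615}, 2021.

\bibitem{L25}
J.-F. Le~Gall.
\newblock The area of spheres in the Brownian plane.
\newblock {\em arXiv:2504.15860}, 2025.

\bibitem{Lions}
T.~Lions.
\newblock Local limits of uniform triangulations with boundaries in high genus.
\newblock {\em arXiv:2603.05491}, 2026.

\bibitem{M13}
G.~Miermont.
\newblock The Brownian map is the scaling limit of uniform random plane quadrangulations.
\newblock {\em Acta Math.}, 210:319--401, 2013.

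\end{thebibliography}

\end{document}
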